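\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{trm}{Theorem}[section]
\newtheorem{lm}[trm]{Lemma}
\newtheorem{prop}[trm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[trm]{Definition}
\newtheorem{rmk}[trm]{Remark}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\DR}{\operatorname{DR}}

\begin{document}
\title[The Koecher principle on strata of differentials]{The Koecher principle on strata of differentials and complete curves in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $g\geq 600$ every nonhyperelliptic component of an abelian stratum $\HH_g(\mu)$ satisfies the Koecher principle: its holomorphic functions are constant, its meromorphic functions are rational, and its algebraic vector bundles have finite dimensional spaces of sections. We also prove that over $\Fp$, for all large $p$, any finite set of points of such a component lies on a complete curve inside the stratum. Both results come from a bound on the orders of poles along the multi-scale boundary and a general criterion for the boundary of a variety to be negative definite.
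\end{abstract}
\maketitle

\section{Introduction}
Let $\mu=(m_1,\ldots,m_n)$ be a partition of $2g-2$. The (projectivized) stratum of differentials of type $\mu$ is the substack
\[\HH_g(\mu)=\Big\{[C,x_1,\ldots,x_n]\in\MM_{g,n}\ \Big|\ \OO_C\Big(\sum m_ix_i\Big)\cong\omega_C\Big\}.\]
We call $\mu$ positive if all $m_i\geq1$. For such $\mu$ the nonhyperelliptic components resemble $\MM_g$ in several ways. Their generic curve has maximal gonality \cite{Bud}, and many of them are of general type in high genus \cite{CCM}.

A basic property of $\MM_g$ for $g\geq3$ is that it has codimension at least two at infinity in its Satake compactification. Hence its holomorphic functions are constant and it contains many complete curves. For strata it has been asked whether they are affine and whether they contain complete curves, see \cite{CY}, and the available results point away from the behaviour of $\MM_g$. The hyperelliptic components, the nonvarying strata and all strictly meromorphic strata are affine \cite{Ch2}. There are no complete curves before projectivizing \cite{Gen}, and Mullane \cite{Mul} has recently shown that $\HH_g(\mu)$ contains none when $g\leq5$. We show that the situation is reversed in high genus.

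\begin{trm}\label{koecher}
Let $g\geq600$, let $\mu$ be a positive partition of $2g-2$ and let $Z$ be a nonhyperelliptic component of $\HH_g(\mu)$ over $\mathbb C$. Then:
\begin{enumerate}
\item every plurisubharmonic function on $Z$, and hence every holomorphic function, is constant;
\item every meromorphic function on $Z$ is rational;
\item the holomorphic sections of an algebraic vector bundle on $Z$ are algebraic and form a finite dimensional space.
\end{enumerate}
\end{trm}

In positive characteristic we obtain the complete curves themselves.

\begin{trm}\label{curves}
Let $g\geq600$ and let $\mu$ be a positive partition of $2g-2$. For all but finitely many primes $p$, any finite set of points of a nonhyperelliptic component of $\HH_g(\mu)$ over $\Fp$ lies on an irreducible complete curve contained in that component.
\end{trm}

We do not have a compactification of $Z$ with small boundary. Its role is played by the following general statement. A smooth quasi-projective complex variety $U$ will be said to have \emph{bounded poles} if there are a smooth projective variety $X\supseteq U$ whose boundary $\Delta=X\setminus U$ is a divisor, an ample divisor $A$ on $X$ and an integer $C\geq0$ such that
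\[H^0(U,kA)=H^0(X,kA+kC\Delta)\quad\text{for all }k\geq0.\]

\begin{trm}\label{criterion}
If $U$ has dimension $d\geq3$ and bounded poles, then $U$ has a smooth projective compactification, whose boundary is a union of prime divisors $E_j$, and an ample divisor $H$ on it for which the matrix $(E_i\cdot E_j\cdot H^{d-2})$ is negative definite.
\end{trm}

The main work is to verify this hypothesis.

\begin{trm}\label{bounded}
For $Z$ as in Theorem \ref{koecher}, every connected finite \'etale cover of $Z$ that is a variety has bounded poles.
\end{trm}

Thus, on such a cover, any finite set of points lies on a surface whose curves at infinity are negative definite. Over $\Fp$ these curves can be contracted projectively, and this gives Theorem \ref{curves}. Over $\mathbb C$ we only obtain an analytic contraction. That is enough for Theorem \ref{koecher}, but the existence of complete curves over $\mathbb C$ remains open. Theorem \ref{curves} does show that they cannot be excluded by an argument that remains valid modulo large primes. We have not optimized the bound $600$.

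To prove Theorem \ref{bounded} we work on the multi-scale compactification \cite{BCGGM} and test effective divisors against $\lambda_{g-1}\lambda_{g-2}$ on the horizontal boundary divisor. For $\mu=(2g-2)$, the normal bundle of this divisor contributes about $-2\log g$ times the number of cuspidal degenerations. Each cusp costs at most $12$, and the remaining terms are controlled by induction on $g$. The other partitions follow by induction on $n$.

The use of nef tautological classes to constrain effective divisors goes back to \cite{Pan}, and Teichm\"uller curves are used for that purpose in \cite{CM}. One of the integrals we need was computed by Blot, Rossi and Sauvaget \cite{BRS}, and we refine it by parity. The variational step in the proof of Theorem \ref{criterion} is in the spirit of \cite{LeX}.

We also use the classification of components \cite{KZ}, \cite{Boi}. Let $\mu$ be positive and $g\geq5$. The strata $\HH_g(\mu)$ and $\HH_{g-1}(\mu,-1,-1)$ have a hyperelliptic component exactly when $\mu=(2g-2)$ or $(g-1,g-1)$. They have two nonhyperelliptic components, distinguished by parity, if all $m_i$ are even, and one otherwise. Here the parity of a point of $\HH_{g-1}(\mu,-1,-1)$ is that of the nodal curve obtained by glueing the two poles. The stratum $\HH_{g-1}(2g-2,-2)$ has a hyperelliptic, an odd and an even component. All these strata are smooth \cite{Pol}. Chow groups have rational coefficients, and we work over $\mathbb C$ unless stated otherwise.

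\section{Properties of varieties with bounded poles}
Throughout this section $U,X,\Delta,A,C$ are as in the definition of bounded poles and $d=\dim U\geq3$. We first find a model on which every hypersurface has almost all of its degree in $U$.

\begin{lm}\label{thin}
For every $\varepsilon>0$ there are a smooth projective compactification $X'$ of $U$ with divisorial boundary and an ample $\mathbb Q$-divisor $H$ on $X'$ with the following property. If $G\geq0$ is an $\mathbb R$-divisor supported on the boundary and $H-G$ is pseudoeffective, then $G\cdot H^{d-1}\leq\varepsilon H^d$.
\end{lm}
\begin{proof}
Put $B=A+C\Delta$ and let $J_m=\mathcal J(\|mB\|)$ be the asymptotic multiplier ideal, which is trivial on $U$. We use three facts from \cite[Sections 11.1 and 11.2]{Laz}. The base ideal of $|mB|$ is contained in $J_m$. We have $J_{lm}\subseteq J_m^l$. There is an $m_0$, independent of $m$, such that $\OO(mB+m_0A)\otimes J_m$ is globally generated.

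Let $\pi\colon X'\to X$ be a resolution of $J_m$ that is an isomorphism over $U$. Write $J_m\OO_{X'}=\OO(-E)$ and $P=m\pi^*B-E$. Then $P+m_0\pi^*A$ is nef and
\[H^0(X',lP)=H^0(U,lmA)\quad\text{for all }l\geq0.\]
Choose an ample $\mathbb Q$-divisor $A'$ differing from $\pi^*A$ by exceptional divisors, and set $H=P+m_0\pi^*A+A'$ and $m'=m+m_0+1$. Both $H$ and $H-P$ are ample. As $H|_U=m'A$, we have $H^d\leq(m'/m)^d\vol(P)$.

By continuity we may assume that $G$ is rational and $H-G$ is big. For a sufficiently divisible $k$, write $k(H-G)$, up to linear equivalence, as the sum of an effective boundary divisor and an effective divisor $Y$ without boundary components. Then $Y\cap U$ is cut out by a section $F$ of $smA$, where $s=km'/m$. A section of $lP$ vanishing on $Y$ is divisible by $F$ on $U$, so
\[h^0(X',lP)-h^0(X',(l-s)P)\leq h^0(Y,lP)\leq\frac{Y\cdot H^{d-1}}{(d-1)!}\,l^{d-1}+o(l^{d-1}).\]
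The last inequality holds because $H-P$ is ample. Summing over the multiples $l$ of $s$ gives $s\vol(P)\leq Y\cdot H^{d-1}$. Therefore
\[G\cdot H^{d-1}\leq H^d-\frac1k\,Y\cdot H^{d-1}\leq\Big(1-(m/m')^{d-1}\Big)H^d,\]
and it suffices to take $m$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Put $\Lambda=4^{d-1}$ and apply Lemma \ref{thin} with $d\Lambda\varepsilon<1$. Let $E_j$ be the boundary components of $X'$. On the compact set of boundary divisors $G\geq0$ with $H-G$ pseudoeffective, consider the continuous function
\[\Phi(G)=\vol(H-G)+d\Lambda\,G\cdot H^{d-1}.\]
We have $\Phi(0)=H^d$, whereas $\Phi(G)<H^d$ if $H-G$ is not big. So $\Phi$ attains its maximum at some $G$ for which $N=H-G$ is big.

The volume is $C^1$ on the big cone, and at a rational class its derivative in the direction $E_j$ is $d$ times the restricted volume $\vol_{X'|E_j}$, see \cite{BFJ}. We differentiate $\Phi$ in the direction $E_j$ and then replace $G$ by a nearby rational effective boundary divisor. This gives
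\[\vol_{X'|E_j}(N)>3^{d-1}\,E_j\cdot H^{d-1}\quad\text{for all }j.\]
In particular no $E_j$ lies in the augmented base locus of $N$, and these restricted volumes are limits of moving intersection numbers \cite[Theorem 2.13]{ELMNP}. Hence, on a resolution $X''\to X'$ of the base ideal of a multiple of $N$, there is a nef $\mathbb Q$-divisor $M$ such that $H-M$ is $\mathbb Q$-effective and
\[\widetilde E_j\cdot M^{d-1}\geq3^{d-1}\,\widetilde E_j\cdot H^{d-1}.\]
Here $\widetilde E_j$ is the strict transform, and we omit pull-backs from the notation. The Khovanskii--Teissier inequality on $\widetilde E_j$ yields
\begin{equation}\label{three}
\widetilde E_j\cdot M\cdot H^{d-2}\geq3\,E_j\cdot H^{d-1}.
\end{equation}

Write $q(D,D')=D\cdot D'\cdot H^{d-2}$ on $X''$ and suppose that the matrix $q(E_i,E_j)$ is not negative definite. Its entries off the diagonal are nonnegative, so there is a nonzero effective $E=\sum e_jE_j$ with $q(E,E)\geq0$. By \eqref{three} we have $q(E,M)\geq3q(E,H)>0$.

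On the other hand, $q$ is negative semidefinite on $H^\perp$ by the Hodge index theorem, and $q(M,M)\geq0$. Decomposing $E$ and $M$ along $H$ and applying the Cauchy--Schwarz inequality on $H^\perp$, we get
\[q(E,M)\leq2\,q(E,H)\,\frac{q(M,H)}{q(H,H)}\leq2\,q(E,H).\]
This is a contradiction.
\end{proof}

\begin{prop}\label{conseq}
The three statements of Theorem \ref{koecher} hold for $U$. Moreover, a model of $U$ over a finitely generated ring has a dense open set of closed fibres in which any finite set of $\Fp$-points lies on an irreducible complete curve.
\end{prop}
\begin{proof}
Take $X',H,E_j$ as in Theorem \ref{criterion}. Call a surface $S\subseteq X'$ \emph{good} if it is a smooth complete intersection of members of some $|rH|$ and meets the $E_j$ in distinct integral curves $\Gamma_j$. By Bertini's theorem every finite subset of $U$ lies on a good surface. The matrix $(\Gamma_i\cdot\Gamma_j)$ is negative definite. By \cite{Gra}, $S\cap U$ is therefore the complement of a finite set in a normal compact analytic surface.

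Plurisubharmonic functions extend across these points \cite{GR}, so they are constant on $S\cap U$. This proves (1).

By Levi's extension theorem, every meromorphic function on $S\cap U$ is rational. Let $f$ be meromorphic on $U$ and let $\varphi\colon X'\to\mathbb P^d$ be a finite map defined by a multiple of $H$. The preimage of a general plane is a good surface. For a rational function $u$ on $X'$, consider $\operatorname{Tr}_\varphi(uf)$ near a general point of $\mathbb P^d$, in general affine coordinates. It is holomorphic there, and it is rational on every nearby line parallel to an axis. A separately rational holomorphic function is rational \cite[Chapter IX, Section 5]{BM}. Letting $u$ run through a basis of $\mathbb C(X')$ over $\mathbb C(\mathbb P^d)$ proves (2).

It follows that holomorphic sections of an algebraic vector bundle are algebraic. Such a bundle embeds in $\OO_U(kA)^{\oplus r}$ for some $k,r\geq0$, and this gives (3).

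Finally, spread out $X',H,E_j$ and consider a fibre over $\Fp$ in which $X'$ is smooth and connected, $H$ is ample and the $E_j$ are integral. The intersection numbers are unchanged, and the given points again lie on a good surface $S$. Negative definiteness provides rational $e_j\geq0$ such that $H|_S+\sum e_j\Gamma_j$ has degree zero on every $\Gamma_j$. This divisor is nef and big, and it is positive on all other curves. A nef and big divisor on a projective surface over $\Fp$ is semiample, see \cite{Art} and \cite[Corollary 0.3]{Keel}. So $S\cap U$ is the complement of a finite set in a projective surface. A general hypersurface section of high degree through the given points is irreducible and avoids this set.
\end{proof}

\section{Hodge integrals on strata of differentials}
Fix $\gamma\geq2$ and put $\xi=\lambda_\gamma\lambda_{\gamma-1}$ and $\beta=|B_{2\gamma}|/(2\gamma)!$, where $B_{2\gamma}$ is the Bernoulli number. An integral over a locus in $\MM_{\gamma,n}$ means the integral over its closure.

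The class $\xi$ vanishes outside the locus of curves with rational tails \cite{Fab}. It can thus be paired with cycles on the fibre powers $\mathcal C^n$ of the universal curve over $\MM_\gamma$. On $\mathcal C^n$ we denote by $K_i$ the relative canonical classes and by $\Delta_{ij}$ the diagonals. The Hodge bundle and the $\psi_i$ are nef, so any product of $\xi$ with $\psi$-classes is nonnegative on effective cycles \cite{DPS}.

Faber's formula, proved for instance in \cite{LX}, states that
\begin{equation}\label{faber}
\int_{\overline\MM_{\gamma,n}}\xi\prod_i\psi_i^{k_i}=2^{1-2\gamma}\beta\,\frac{(2\gamma-3+n)!}{\prod_i(2k_i-1)!!}
\end{equation}
when $\sum k_i=\gamma-2+n$ and all $k_i>0$. By the string equation it remains true if one $k_i$ is zero, with $(-1)!!=1$.

For a divisor $D$ of relative degree zero on a family $\pi$ of smooth genus $\gamma$ curves, put $\Theta(D)=-\frac12\pi_*(D^2)$. The pull-back of the zero section of the Jacobian under $\OO(D)$ is $\DR(D)=\Theta(D)^\gamma/\gamma!$, and $\Theta(D)^{\gamma+1}=0$, see \cite{DM} and \cite{Hain}. Define a polynomial by
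\[P(b)=\int_{\mathcal C^2}\xi\cdot\DR\big((b-1)x+(2\gamma-1-b)y-K\big).\]

\begin{lm}\label{poly}
We have $P(b)=\beta\int_1^b(t-1)(t-2)\cdots(t-2\gamma+1)\,dt$.
\end{lm}
\begin{proof}
On $\mathcal C^2$, viewed inside $\overline\MM_{\gamma,2}$, the theta class of this divisor is
\[\tfrac12\big(b^2\psi_x+(2\gamma-b)^2\psi_y-\kappa_1-(2\gamma-1)^2\Delta_{xy}\big).\]
Since $\psi_x\Delta_{xy}=\psi_y\Delta_{xy}=0$, the terms of $P$ involving $\Delta_{xy}$ do not depend on $b$. Nor do those involving neither $\psi_x$ nor $\psi_y$.

We evaluate the other terms with \eqref{faber}, letting $z^2$ record the degree. The class $\exp(-z^2\kappa_1/2)$ is obtained by adding $m$ points, each with the insertion $\psi(1-e^{z^2\psi/2})$, dividing by $m!$ and summing over $m$. Each added point contributes the factor $1-\sinh(z)/z$, and an insertion $e^{a^2z^2\psi/2}$ contributes $\cosh(az)$. Thus, up to an additive constant, $P(b)$ equals
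\[2^{1-2\gamma}\beta\,(2\gamma-1)!\ [z^{2\gamma}]\ \cosh(bz)\cosh((2\gamma-b)z)\Big(\frac z{\sinh z}\Big)^{2\gamma}.\]
We differentiate and substitute $w=e^{2z}-1$:
\[P'(b)=2^{1-2\gamma}\beta\,(2\gamma-1)!\operatorname*{Res}_{z=0}\frac{e^{(2b-2\gamma)z}\,dz}{\sinh^{2\gamma}z}=\beta\,(2\gamma-1)!\binom{b-1}{2\gamma-1}.\]
Lastly $P(1)=0$, because for $b=1$ the integrand is pulled back from $\mathcal C^1$.
\end{proof}

We set
\[h=\int_{\HH_\gamma(2\gamma-2)}\xi,\qquad h_0=\int_{\HH^{\rm hyp}_\gamma(2\gamma-2)}\xi,\qquad s=\int_{\HH_\gamma(2\gamma,-2)}\xi .\]
The two simple poles in a stratum $\HH_\gamma(\mu,-1,-1)$ are always called $u$ and $v$.

\begin{lm}\label{numbers}
\begin{enumerate}
\item We have $(2\gamma-1)h=P(0)$ and $s=P(-1)-P(0)$. The components of either parity contribute at most $\frac12(1+2^{-\gamma})P(-1)$ to $s$.
\item We have $h_0\leq4^\gamma\beta$, and the hyperelliptic component contributes $(2\gamma+1)h_0$ to $s$.
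\item The integrals of $\xi\psi_u$ over $\HH_\gamma^{\rm hyp}(2\gamma,-1,-1)$ and of $\xi\psi_u^2$ over $\HH^{\rm hyp}_\gamma(\gamma,\gamma,-1,-1)$ are at most $5\gamma h_0$.
\end{enumerate}
\end{lm}
\begin{proof}
(1) For $b=0$ and $b=-1$, the preimage of the zero section has pure codimension $\gamma$. It consists of the corresponding meromorphic stratum, with multiplicity one, and of the copy of $\HH_\gamma(2\gamma-2)$ in the diagonal, with multiplicity $2\gamma-1$, see \cite{HS}. The meromorphic stratum is empty for $b=0$. This gives the two equalities.

For $b=-1$, pass to the cover of $\mathcal C^2$ parametrizing theta characteristics $\theta$ of a given parity, which has degree $2^{\gamma-1}(2^\gamma\pm1)$. The locus $\theta\cong\OO(\gamma y-x)$ maps isomorphically onto the part of the preimage with that parity. Its class is $4^{-\gamma}$ times the pull-back of $\DR(2\gamma y-2x-K)$, and the bound follows.

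(2) The preimage of the zero section under $2x-2y$ is the disjoint union of the diagonal and the locus of pairs of distinct Weierstrass points on hyperelliptic curves. The second locus is $\HH_\gamma^{\rm hyp}(2\gamma,-2)$. It has the expected dimension and has degree $2\gamma+1$ over $\HH_\gamma^{\rm hyp}(2\gamma-2)$. As multiplication by $2$ is \'etale, the diagonal contributes $\DR(x-y)$. The integral of $\xi\cdot\DR(x-y)$ is the leading coefficient $\beta/2\gamma$ of $P$. Hence $(2\gamma+1)h_0\leq(4^\gamma-1)\beta/2\gamma$.

(3) The difference between $K_u+\sum_{i\neq u}\Delta_{ui}$ and $\psi_u$ is an effective sum of boundary divisors. The first locus is fibred over $\HH^{\rm hyp}_\gamma(2\gamma-2)$ with fibre $C$, on which this class has degree $4\gamma+1$. The second is fibred over the hyperelliptic locus of $\MM_\gamma$ with fibre $C\times C$. There the class is numerically a sum of $4\gamma+2$ fibres of one ruling and $2$ of the other. It is nef with square $16\gamma+8$, and the base has $\xi$-degree $h_0/(2\gamma+2)$.
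\end{proof}

The next result is the source of negativity. The sum over the two parities is evaluated in \cite[(4.3)]{BRS}.

\begin{prop}\label{psi}
Let $W^+$ and $W^-$ be the unions of the even and of the odd components of $\HH_\gamma(2\gamma,-1,-1)$. Then
\[\int_{W^\pm}\xi\psi_u\geq\tfrac12\big(1-2^{1-\gamma}\big)|B_{2\gamma}|.\]
\end{prop}
\begin{proof}
Call the zero $x$ and let $\psi'=K_u+\Delta_{uv}$ be the pull-back of $\psi_u$ from $\overline\MM_{\gamma,2}$. As $\psi_u-\psi'$ is a boundary divisor, it is enough to bound the integrals of $\xi\psi'$.

We begin with their sum. On $\mathcal C^3$ consider $D_b=2\gamma x+(b-1)u-(b+1)v-K$. The class $\DR(D_0)$ is that of the closure of $W^+\cup W^-$. Differentiating the polynomial identity $\Theta(D_b)^{\gamma+1}=0$ gives $\DR(D_b)\cdot\pi_*(D_b\cdot(u-v))=0$, that is,
\[b\,(K_u+K_v+2\Delta_{uv})\cdot\DR(D_b)=2\gamma\,(\Delta_{xu}-\Delta_{xv})\cdot\DR(D_b).\]
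The right side has $\xi$-degree $2\gamma(P(-b)-P(b))$. Dividing by $b$, setting $b=0$ and using the symmetry between $u$ and $v$, we find
\begin{equation}\label{sum}
\int_{W^+\cup W^-}\xi\psi'=-2\gamma P'(0)=|B_{2\gamma}|.
\end{equation}

Now we compute the difference. The class $\xi\psi'$ vanishes on the boundary of $\overline\MM_{\gamma,2}$. So we may work on the universal curve over $\MM_{\gamma,2}$, where $u\neq v$ and $x$ is arbitrary. Put $\Delta=\Delta_{xu}+\Delta_{xv}$, so that $\psi_x=K_x+\Delta$ and $\psi_x\Delta=0$. Pass to the cover of degree $4^\gamma$ parametrizing square roots $\theta$ of $\omega_C(u+v)$.

The sum of residues defines a nondegenerate quadratic form on the bundle
\[V=H^0\big(\theta(\gamma x)/\theta(-\gamma x-u-v)\big)\]
of rank $2\gamma+2$, and $E=H^0(\theta(\gamma x))$ is a maximal isotropic subbundle. The plane $\theta|_{u+v}$ has two isotropic lines, which are the two ways of glueing $\theta$ to a theta characteristic of the nodal curve $C/(u\sim v)$. Their preimages in $H^0(\theta/\theta(-\gamma x-u-v))$ are maximal isotropic subbundles $F_\pm\subseteq V$ meeting in codimension one. The space $E\cap F_\pm$ is the space of sections of the glued theta characteristic, and we choose the labels according to its parity.

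Let $L_\pm\subseteq F_\pm$ be the preimages of the two lines in $\theta(-\gamma x)|_{u+v}$. They are line subbundles, also along $\Delta$, with $c_1(L_\pm)=-\gamma\Delta$. The inclusion $L_\pm\subseteq E$ holds exactly when $\theta\cong\OO(\gamma x)$ and the parity is $\pm$. This locus is a closed subscheme of the smooth stratum, so it is reduced and maps isomorphically to $W^\pm$. By the basic formula for quadric bundles (\cite{EG}, \cite[Appendix B]{AF}), its class is
\[\tfrac12\big(c_\gamma(V-E-L_\pm)+\epsilon_\pm\,c_\gamma(F_\pm/L_\pm)\big),\]
where the sign $\epsilon_\pm$ is determined by the parity of $\dim E\cap F_\pm$, and $\epsilon_+=-\epsilon_-$.

Neither Chern class depends on the label. Filtering $F_\pm$ by the order of vanishing at $x$ gives
\[c(F_\pm/L_\pm)=\frac{\prod_{j=0}^{\gamma-1}\big(1+(j+\frac12)K_x-\frac12\Delta\big)}{1-\gamma\Delta}.\]
Under the substitution $\Delta=-K_x$ this becomes $\prod_{j=1}^{\gamma-1}(1+jK_x)$, which has no term of degree $\gamma$. In view of $\Delta(K_x+\Delta)=0$, it follows that $c_\gamma(F_\pm/L_\pm)=2^{-\gamma}(2\gamma-1)!!\,\psi_x^\gamma$. Hence
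\[[W^+]-[W^-]=\pm\,2^\gamma(2\gamma-1)!!\,\psi_x^\gamma.\]
Since $\psi_x\psi'=\psi_x\psi_u$, formula \eqref{faber} shows that the integrals of $\xi\psi'$ over $W^+$ and $W^-$ differ by $2^{1-\gamma}|B_{2\gamma}|$. Together with \eqref{sum}, this proves the proposition.
\end{proof}

\begin{lm}\label{estimates}
Let $\gamma\geq500$. Then:
\begin{enumerate}
\item $|B_{2\gamma}|\geq6.48\,s$;
\item $(2\gamma-1)^2h\leq s$, and $(2\gamma-1)^2h\leq0.89\,s$ if $\gamma\leq600$;
\item $h_0\leq\gamma^{-10}h$;
\item each nonhyperelliptic component of $\HH_\gamma(2\gamma,-2)$ has $\xi$-degree between $0.498\,s$ and $0.501\,s$.
\end{enumerate}
\end{lm}
\begin{proof}
Put $f(t)=\beta\prod_{j=2}^{2\gamma}(j-t)$, so that $f(0)=|B_{2\gamma}|$. Lemmas \ref{poly} and \ref{numbers} give
\[s=\int_0^1f(t)\,dt,\qquad(2\gamma-1)h=\int_0^1f(t)\,\frac{1-t}{2\gamma-t}\,dt.\]

We have $f(t)\leq f(0)\exp(-t\sum_{j=2}^{2\gamma}1/j)$, and $\sum_{j=2}^{1000}1/j>6.48$. This gives (1).

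Next, $(2\gamma-1)^2h\leq\int_0^1(1-t)f(t)\,dt\leq s$. If $\gamma\leq600$, then $-f'/f<9$ on $[0,1]$. The mean of $t$ for the density $f$ is then at least its mean for the density $e^{-9t}$, which exceeds $0.11$. This gives (2).

The second integral is at least $\beta(2\gamma-2)!/2$, so (3) follows from $h_0\leq4^\gamma\beta$.

By (2) we have $P(-1)\leq(1+\frac1{999})s$, so the upper bound in (4) follows from Lemma \ref{numbers}(1). The lower bound follows by subtracting the other two components from $s$.
\end{proof}

\section{Orders of poles on strata of differentials}
Let $Z$ be a component of $\HH_g(\mu)$, where for the moment $g\geq1$, $n\geq1$ and all $m_i\geq0$. We recall what we need about its multi-scale compactification $\overline Z$ from \cite{BCGGM} and \cite[Sections 4 and 7]{CMZ}.

The stack $\overline Z$ is smooth and proper, with normal crossing boundary. In particular, different components of a stratum have disjoint compactifications. It carries the line bundle $\eta$ spanned by the differential on the top level. The boundary consists of the horizontal divisor $D_h$ and of vertical prime divisors. The branches of $D_h$ are cut out by the smoothing parameters of the nodes at which the differential has simple poles.

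A vertical divisor $D$ corresponds to a graph with two levels, and $\ell_D$ denotes the least common multiple of its prong numbers. If $t$ is a local equation of $D$, the bottom level is scaled by $t^{\ell_D}$ with respect to the top level. A finite cover of $D$ is finite over the product of the two level strata. Away from the other vertical divisors we have $\OO(\ell_DD)|_D\cong\eta^\perp\otimes\eta^{-1}$ on this cover, where $\eta^\perp$ is the tautological bundle of the bottom level. Each vertex $w$ of the top level determines a component $Z_w$ of a stratum of holomorphic differentials.

\begin{defi}
For a nonzero $F\in H^0(Z,\eta^k)$, let $a(F)$ be the least integer $a\geq0$ such that $F$ has a pole of order at most $a$ along every component of $D_h$. Let $c(Z)$ be the least $c\geq0$ such that $k+c\,a(F)\geq0$ for all $k\in\mathbb Z$ and all such $F$. For a vertical divisor $D$, put $c_D=\sum_wc(Z_w)$, the sum being over the top level.
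\end{defi}

\begin{lm}\label{teich}
We have $c(Z)\leq12g$.
\end{lm}
\begin{proof}
Square-tiled surfaces are dense, so there is a Teichm\"uller curve $T\subseteq Z$ on which $F$ does not vanish identically. Its closure meets no vertical divisor, and $0<\lambda\cdot T\leq g\,\eta\cdot T$, see \cite{CM}. Horizontal nodes on $T$ are nonseparating by the residue theorem, so $D_h\cdot T=\delta_{\rm irr}\cdot T\leq12\lambda\cdot T$. Therefore
\[0\leq(k\eta+a(F)D_h)\cdot T\leq(k+12g\,a(F))\,\eta\cdot T.\qedhere\]
\end{proof}

\begin{lm}\label{vertical}
The order of the pole of $F$ along a vertical divisor $D$ is at most $\ell_D(k+c_D\,a(F))$.
\end{lm}
\begin{proof}
Let $N\in\mathbb Z$ be this order and put $a=a(F)$. Away from the other vertical divisors, $F$ restricts to a nonzero section of $\eta^k(ND+aD_h)|_D$. Restrict it further to a component of the fibre over a general point of the bottom level stratum. There $\OO(\ell_DD)\cong\eta^{-1}$, and this component is finite over the top level stratum with its horizontal boundary included.

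Taking a power and then the norm, we obtain for some $r>0$ a nonzero section of $\eta^{r(k-N/\ell_D)}$ on the top level stratum, with horizontal poles of order at most $ra$. This is a homogeneous function on $\prod_w\widehat Z_w$, where $\widehat Z_w$ is the $\mathbb C^*$-bundle of nonzero differentials over $Z_w$.

The torus that scales the factors separately preserves the horizontal divisors. So a nonzero isotypic part of our function satisfies the same bound on poles. It is a section of $\boxtimes_w\eta^{k_w}$ with $\sum k_w=r(k-N/\ell_D)$. Restricting it to one factor at a time gives $k_w\geq-ra\,c(Z_w)$, and we add these inequalities.
\end{proof}

It remains to bound $a(F)$. From now on $\mu$ is positive, $Z$ is nonhyperelliptic and $\gamma=g-1\geq500$. By the classification recalled in the introduction, $D_h$ is irreducible, see also \cite{DGL}. It is the image of the glueing map $j\colon\overline W\to\overline Z$, where $W$ is the nonhyperelliptic component of $\HH_\gamma(\mu,-1,-1)$ corresponding to $Z$. As $\dim W=2\gamma+n-1$, the class
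\[\alpha=\xi\,\psi_u^{n-1}\]
is a curve class on $\overline W$. It is nonnegative on effective divisors.

\begin{lm}\label{types}
A boundary divisor $B$ of $\overline W$ with $B\cdot\alpha\neq0$ is vertical and of one of the following types.
\begin{itemize}
\item[(T)] The top level is a component $T$ of $\HH_\gamma(2\gamma-2)$, and the bottom level is a rational tail containing all markings. Here $\ell_B=2\gamma-1$.
\item[(M)] The bottom level is a rational tail containing only $x_i$ and $x_{i'}$. Here $n\geq2$ and $\ell_B=m_i+m_{i'}+1$.
\item[(C)] The top level is a rational tail containing only $u$ and $v$, and the bottom level is a component of $\HH_\gamma(2\gamma,-2)$. Here $n=1$ and $\ell_B=1$.
\end{itemize}
\end{lm}
\begin{proof}
The general curve in $B$ consists of a smooth curve $C$ of genus $\gamma$ with rational trees attached. A horizontal node would separate $u$ from $v$, by the residue theorem. Its rational side would then contain no $x_i$ and be unstable. So $B$ is vertical.

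The points $u$ and $v$ have opposite residues, so they lie on the same level. A rational component of the top level must contain both of them, and all its other special points are nodes with prong number $1$.

If $u,v$ are on the bottom level, then the top level is $C$. The classes $\xi$ and $\psi_u$ come from different levels, so the top level stratum has dimension $2\gamma-1$. Thus $C$ has only one special point, and this is type (T).

If $u,v$ are on the top level, they lie on the same component. If it is $C$, then $\alpha$ comes from the top level, which must have dimension $2\gamma+n-2$. So $C$ has $n+1$ special points, and this is type (M).

Otherwise $u,v$ lie on a rational component $Q$. A rational component attached only to $Q$ would have a single double pole and no zeros, so it would be unstable. Hence $Q$ has only one node, $\psi_u$ vanishes on $B$, and $n=1$. If $C$ were on the top level too, the relative scale of $C$ and $Q$ would give that level dimension at least $2\gamma>\dim B$. So $C$ is on the bottom level, and this is type (C).
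\end{proof}

We write $c_B$ for $c_D$, where $D$ is the vertical divisor containing $j(B)$. The top level of $D$ is $T$ in type (T), a component of a genus $g$ stratum with $n-1$ zeros in type (M), and $\HH_1(0)$ in type (C).

\begin{prop}\label{key}
If $F\in H^0(Z,\eta^k)$ is nonzero and $a(F)>0$, then
\[a(F)\Big((\psi_u+\psi_v)\cdot\alpha-\sum_Bc_B\,\ell_B\,B\cdot\alpha\Big)\leq k\sum_{B\text{ of type (M) or (C)}}\ell_B\,B\cdot\alpha.\]
\end{prop}
\begin{proof}
Let $N_D$ be the order of the pole of $F$ along $D$. The closure of the zero divisor of $F$ has class $k\eta+a(F)D_h+\sum N_DD$. It does not contain $D_h$, so its pull-back to $\overline W$ is nonnegative on $\alpha$.

The class $j^*D_h$ is the sum of $-\psi_u-\psi_v$ and of horizontal divisors of $\overline W$, and the latter vanish on $\alpha$. The residue at $u$ is a section of $\eta^{-1}$ on $\overline W$. It vanishes exactly along the divisors $B$ with $u$ on the bottom level, to order $\ell_B$. Hence $\eta\cdot\alpha=-\sum_{\rm(T)}\ell_B\,B\cdot\alpha$. Now bound the $N_D$ by Lemma \ref{vertical}.
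\end{proof}

\begin{lm}\label{tails}
For a component $T$ of $\HH_\gamma(2\gamma-2)$, the sum of $B\cdot\alpha$ over the divisors of type (T) with top level $T$ equals $d_T\int_T\xi$, with $0\leq d_T\leq2\gamma$. If $T$ is nonhyperelliptic, then $d_T\leq\gamma$ for $n=1$ and $d_T\geq\gamma$ for $n\geq2$.
\end{lm}
\begin{proof}
On the tail, put the node at $0$, $u$ at $\infty$, $v$ at $w_0$ and $x_i$ at $w_i$. Then $\psi_u$ is the pull-back of the hyperplane class under Kapranov's map $(w_0:\cdots:w_n)$ to $\mathbb P^n$. The differential is
\[\frac{\prod_i(w-w_i)^{m_i}\,dw}{w^{2\gamma}(w-w_0)}.\]
The global residue condition says that its residue at $0$ vanishes, that is, $\prod_i(w_0-w_i)^{m_i}=w_0^{2\gamma}$. This is a reduced hypersurface of degree $2\gamma$. All its components meet $\MM_{0,n+3}$, apart from the point $w_1=0$ when $n=1$. Each of them, together with $T$, gives one boundary divisor. So $d_T$ is the total degree of those components for which this divisor lies in $\overline W$.

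If $T$ is nonhyperelliptic, the divisor lies on a nonhyperelliptic component. This settles the case where some $m_i$ is odd. If all $m_i$ are even, the hypersurface splits into the two halves $\prod_i(w_0-w_i)^{m_i/2}=\pm w_0^\gamma$, of degree $\gamma$ each. On the genus one curve obtained from the tail by glueing $u$ to $v$, the theta characteristic is trivial for the sign $+$ and nontrivial for the sign $-$. Parity is additive across a separating node \cite{Cor}, so exactly one half belongs to $\overline W$.
\end{proof}

We treat the partition of length one first.

\begin{prop}\label{minimal}
Let $g\geq592$ and let $Z$ be a nonhyperelliptic component of $\HH_g(2g-2)$. Then $c(Z)=0$, and $0.9\,a(F)\leq k$ for every nonzero $F\in H^0(Z,\eta^k)$.
\end{prop}
\begin{proof}
Let $c_g$ be the larger of the numbers $c(Z)$ for the two nonhyperelliptic components in genus $g$, and let $g\geq501$.

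A component of $\HH_\gamma(2\gamma,-2)$ gives exactly one divisor of type (C) in the compactification of $\HH_\gamma(2\gamma,-1,-1)$. The hyperelliptic one lies on the hyperelliptic component, and the other two have different parities. So $\overline W$ has one divisor of type (C). Its $\alpha$-degree $s'$ satisfies $0.498\,s\leq s'\leq0.501\,s$ by Lemma \ref{estimates}.

Proposition \ref{psi} and Lemma \ref{numbers}(3) give the first inequality below, and Lemmas \ref{teich} and \ref{tails} give the second:
\begin{align*}
(\psi_u+\psi_v)\cdot\alpha&\geq(1-2^{1-\gamma})|B_{2\gamma}|-10\gamma h_0,\\
\sum_Bc_B\,\ell_B\,B\cdot\alpha&\leq12s'+c_{g-1}\,\gamma(2\gamma-1)h+48\gamma^3h_0.
\end{align*}
By Lemma \ref{estimates},
\[(1-2^{1-\gamma})|B_{2\gamma}|-12s'-(10\gamma+48\gamma^3)h_0\geq0.46\,s\geq0.9\,s',\]
and for $\gamma\leq600$ we also have $\gamma(2\gamma-1)h\leq0.446\,s\leq0.9\,s'$. The right side in Proposition \ref{key} is $ks'$. We conclude that
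\begin{equation}\label{rec}
0.9\,(1-c_{g-1})\,a(F)\leq k\qquad\text{if }g\leq601\text{ or }c_{g-1}=0.
\end{equation}
This also holds when $a(F)=0$, by Lemma \ref{teich}. In particular $c_g\leq0.9\max(c_{g-1}-1,0)$ in these cases.

Since $c_{500}\leq6000$, we get $c_{590}\leq6000\cdot0.9^{90}<1$. Hence $c_g=0$ for all $g\geq591$, and \eqref{rec} finishes the proof.
\end{proof}

\begin{rmk}
The inequality of Proposition \ref{key} can be tested in low genus. For $\HH_3^{\rm odd}(4)$ one has $(\psi_u+\psi_v)\cdot\alpha=36\beta$ and $s'=10\beta$, and the divisors of type (T) have total weight $\sum\ell_B\,B\cdot\alpha=9\beta/2$. Starting from $c(\HH_2(2))=40/3$, we obtain $c(\HH_3^{\rm odd}(4))\leq72/5$. This value is attained by the inverse of the discriminant of the $E_6$ singularity.
\end{rmk}

\begin{prop}\label{general}
Let $g\geq600$, let $\mu$ be positive and let $Z$ be a nonhyperelliptic component of $\HH_g(\mu)$. Then $c(Z)=0$, and there is a constant $C>0$ such that every nonzero $F\in H^0(Z,\eta^k)$ has poles of order at most $Ck$ along all boundary divisors of $\overline Z$.
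\end{prop}
\begin{proof}
We have $c_D\leq12g$ for every vertical divisor $D$. By Lemma \ref{vertical}, it therefore suffices to find $C'>0$ with $a(F)\leq C'k$. This also gives $k\geq0$, hence $c(Z)=0$. We use induction on $n$, the case $n=1$ being Proposition \ref{minimal}.

Let $n\geq2$. By Lemma \ref{teich} and Proposition \ref{key}, we only need to prove that
\begin{equation}\label{goal}
(\psi_u+\psi_v)\cdot\alpha>\sum_Bc_B\,\ell_B\,B\cdot\alpha.
\end{equation}
The class $\psi_u$ is the sum of a nef class pulled back from $\overline\MM_{\gamma,1}$ and of the divisors of rational tails containing $u$. So the left side is at least $\sum_{\rm(T)}B\cdot\alpha$. By Lemma \ref{tails} it is at least $\gamma(h-h_0)$.

On the right side, $c_B=0$ whenever the top level is nonhyperelliptic. This holds by Proposition \ref{minimal} in type (T) and by the induction hypothesis in type (M). The divisors of type (T) with hyperelliptic top level contribute at most
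\[12\gamma\cdot(2\gamma-1)\cdot2\gamma h_0\leq48\gamma^3h_0.\]
Divisors of type (M) with hyperelliptic top level occur only for $n\leq3$, and there are at most three of them. By Lemma \ref{numbers}(3) they contribute at most
\[3\cdot12g\cdot(2g-1)\cdot5\gamma h_0\leq400\gamma^3h_0.\]
Since $h_0\leq\gamma^{-10}h$, inequality \eqref{goal} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bounded}]
Let $U\to Z$ be the cover. On $Z$ we have $\kappa_1=(2g-2+n)\eta$, see \cite{Ch1}, and $\kappa_1$ is ample on $\overline\MM_{g,n}$. So $\eta$ is ample on $U$. Resolving the closure of $U$ in a projective embedding, we obtain a smooth projective $X\supseteq U$ with divisorial boundary and an ample divisor $A$ whose restriction to $U$ is a multiple of $\eta$.

A section $F\in H^0(U,\eta^k)$ satisfies its characteristic equation $F^r+F_1F^{r-1}+\cdots+F_r=0$, with $F_i\in H^0(Z,\eta^{ik})$. By Proposition \ref{general}, each $F_i$ extends to a section of $L^{ik}$, where $L=\eta(C\,\partial\overline Z)$ and we take $C$ to be an integer.

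Let $E$ be a boundary component of $X$. As $\overline Z$ is proper, the spectrum of a finite extension of the valuation ring of $E$ maps to $\overline Z$. The equation shows that $F$ is a regular section of $L^k$ over this ring. So the order of the pole of $F$ along $E$ is bounded by a fixed multiple of $k$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{koecher} and \ref{curves}]
Let $U$ be a connected component of the preimage of $Z$ in the moduli space of pointed curves with level $3$ structure. It is a smooth quasi-projective variety, finite \'etale over $Z$, and it has bounded poles by Theorem \ref{bounded}. The statements of Theorem \ref{koecher} hold on $U$ by Proposition \ref{conseq}, and they descend to $Z$.

The stack $\HH_g(\mu)$ is defined over $\mathbb Z$. For all but finitely many $p$, its nonhyperelliptic components over $\Fp$ are the reductions of the complex ones. Spread out the finite surjective map $U\to Z$ over a finitely generated ring. Every dense open subset of its spectrum has $\Fp$-points for all but finitely many $p$. Given finitely many points of the reduction of $Z$, lift them to the reduction of $U$. By Proposition \ref{conseq} the lifts lie on an irreducible complete curve, and its image is the required curve.
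\end{proof}

\end{document}
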